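\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sU}{\mathsf U}
\newcommand{\sW}{\mathsf W}
\newcommand{\pp}{\mathsf p}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Li}{Li}
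\DeclareMathOperator{\Op}{Op}
\allowdisplaybreaks

\title[Integrable MFT for superdiffusive harmonic chains]{Integrable Macroscopic Fluctuation Theory and exact current large deviations for superdiffusive harmonic chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two infinite harmonic chains with a conservative exchange noise, in which energy spreads according to a $3/4$-fractional heat equation. When the two half-lines start at different temperatures, we prove that the heat crossing the origin up to time $t$ satisfies a large deviations principle with speed $t^{2/3}$. The rate function is obtained in closed form, as the Legendre transform of a polylogarithm of index $4/3$. This is the superdiffusive counterpart of the Derrida--Gerschenfeld formula. We also compute the temperature profile that accompanies an atypical current. The proof derives the non-local macroscopic fluctuation equations from the microscopic dynamics, shows that they have a Lax pair, and solves them by inverse scattering.
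\end{abstract}

\maketitle

\section{Introduction}

Numerical experiments of the late 1990s showed that Fourier's law fails in one-dimensional chains of oscillators that conserve momentum \cite{LLP03}. Basile, Bernardin and Olla \cite{BBO06} proposed a tractable model of this phenomenon: a harmonic chain perturbed by a local noise that conserves energy and momentum. A variant with a single sound mode was introduced by Bernardin and Stoltz \cite{BS12}. In chains of this type, energy travels a distance of order $t^{2/3}$ in time $t$, and it follows a $3/4$-fractional heat equation \cite{JKO15,BGJ16}.

\subsection*{Macroscopic Fluctuation Theory and Anomalous Transport}
The probability of an atypical evolution of a diffusive system is described by the Macroscopic Fluctuation Theory (MFT) \cite{BDGJL15}. A central time-dependent problem of this theory is the law of the current through the origin of an infinite system that starts from a step profile. Derrida and Gerschenfeld solved it for the symmetric exclusion process by the Bethe ansatz \cite{DG09a}, and they used MFT to carry the answer over to the Kipnis--Marchioro--Presutti model of heat conduction \cite{DG09b}. The speed is $t^{1/2}$, and the generating function is a polylogarithm of index $3/2$. Mallick, Moriya and Sasamoto later recovered this formula from the integrability of the MFT equations \cite{MMS22}.

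An MFT for superdiffusive systems was proposed by Bernardin and Chetrite \cite{BC25} for Ginzburg--Landau dynamics with long-range interactions. Bernardin, Gon\c calves and Mangi \cite{BGM26} made it rigorous for a quadratic potential, and their paper is the starting point of the present one. In their model the long jumps are part of the microscopic rule, and the conserved field is Gaussian. In a chain of oscillators, by contrast, all interactions are local, the conserved field is the energy, and the fractional operator appears only in the limit. We ask whether the large deviations of heat in such a chain can be computed exactly.

\subsection*{Contribution and difficulties}
They can. Consider the harmonic chain with sound speed $c$ in which neighbouring momenta are exchanged at rate one. Start it at temperature $T_-$ to the left of the origin and $T_+$ to the right, and let $Q_t$ be the heat that crosses the origin up to time $t$. We prove that, for $-1/T_+<\lambda<1/T_-$,
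\begin{equation}\label{eq:intro}
\lim_{t\to\infty}t^{-2/3}\log\EE\big[e^{\lambda Q_t}\big]
=-\frac{3c}{2\pi}\int_0^\infty\log\Big(1-\big[\lambda(T_--T_+)+\lambda^2T_-T_+\big]e^{-k^3}\Big)\,dk .
\end{equation}
This yields a full large deviations principle (LDP) for $Q_t$ (Theorem \ref{thm:ldp}). The same holds for the Bernardin--Stoltz chain, with another prefactor. We also obtain the limiting law of the transmission eigenvalues of the chain (Theorem \ref{thm:eig}) and the temperature profile under the tilted measure (Theorem \ref{thm:profile}). The reason for these formulas is that the MFT equations of the chain, although non-local and not quadratic in the conjugate field, are integrable (Theorem \ref{thm:lax}). No weak-noise or kinetic limit is taken, and no microscopic integrability is used.

There are three difficulties. First, the energy of a site has only exponential tails, so the classical superexponential estimates are not available; see \cite[Section 3.3]{BGL05} and the introduction of \cite{BGM26}. We condition on the exchange times. The dynamics then becomes a random orthogonal operator, and every generating function becomes a Fredholm determinant. We prove superexponential concentration for the traces in its expansion. These traces are the moments of a measure on $[0,1]$, so they determine the answer on the whole range of $\lambda$.

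Second, on the length scale $n$ the current is carried by about $\sqrt n$ sound modes, which are not in local equilibrium. We eliminate them with a corrector that solves an operator Riccati equation. The result is a rigorous derivation of the time-dependent MFT equations (Theorem \ref{thm:mft}).

Third, these equations have to be solved. The key observation is that the propagation of each sound mode through the medium is the auxiliary linear problem of the Heisenberg ferromagnet, with the inverse mean free path as spectral parameter. Any superposition of sound modes therefore preserves that spectral problem.

\subsection*{Related works}
The open chain is studied in \cite{LMP09,KO25}, and its Gaussian fluctuations in \cite{KBSKD19}. Higher cumulants of anomalous heat currents were investigated by physical and numerical methods in \cite{BDG10,DSR18}. Large deviations for independent L\'evy walkers and L\'evy flights are discussed in \cite{DSD13,BH26}. We know of no earlier appearance of \eqref{eq:intro}, even as a conjecture.

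Several ideas used below come from elsewhere. Expressing counting statistics through transmission eigenvalues goes back to Levitov and Lesovik \cite{LL93}, and covariance matrices conditioned on the noise are the basic object of \cite{BJ19}. The linear part of our corrector is close to the test functions of \cite{BGJ16}. Inverse scattering was applied to diffusive large deviation problems in \cite{KLD21,BSM22,MMS22}. Our reduction of the step problem to a scalar Wiener--Hopf factorization follows the scheme of \cite{MMS22}; see also \cite{GPRIB22}. Spin variables for MFT appear in \cite{TKL08}, and the spectral problem is Takhtajan's \cite{T77}. Flows generated by a transmission coefficient are used in \cite{KV19}, and integrable equations with fractional dispersion are constructed in \cite{ABC22}.

\subsection*{Outline of the article}
Section \ref{sec:main} contains the models and the statements. Section \ref{sec:macro} studies the macroscopic equations and constructs the Lax pair. In Section \ref{sec:micro} these equations are derived from the microscopic dynamics, and in Section \ref{sec:scat} they are solved for step data. Section \ref{sec:ldp} proves the results on the current. Three estimates on the evolution of quadratic forms are proved in the appendices.

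\section*{Notations}

\subsection*{Function Spaces}
Let $\mathscr B$ be the space of smooth functions on $\RR$ that are bounded together with all their derivatives. Let $\mathscr A\subset\mathscr B$ consist of those that are integrable together with all their derivatives, and let $\mathscr D=\{a\in\mathscr B: a'\in\mathscr A\}$. These are Fr\'echet algebras whose natural seminorms are translation invariant. A prime is a derivative in the space variable $u$. We write $\hat a(\xi)=\int e^{-i\xi u}a(u)\,du$ and $\langle\xi\rangle=1+|\xi|$.

\subsection*{Operators}
The scalar products of $L^2(\RR)$ and of $\mathfrak h=\ell^2(\ZZ,\RR^d)$ are both written $\langle\cdot,\cdot\rangle$. For an operator $X$ on $\mathfrak h$, the operator, Hilbert--Schmidt and trace norms are $\|X\|$, $\|X\|_2$ and $\|X\|_1$. The scaling parameter $n\ge1$ is real, and the constants implied by $\lesssim$ and $O(\cdot)$ do not depend on it.

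\subsection*{Formal Series}
A \emph{series} is a formal power series $a=\sum_{j\ge0}\omega^ja^{(j)}$, and $a=O(\omega^j)$ means that its first $j$ coefficients vanish. Every estimate or limit involving series is understood separately for each coefficient, with constants that may depend on the order. In an upper bound, $|a|$ stands for the sum of the norms of finitely many coefficients. Equivalently, one computes modulo a fixed power of $\omega$.

\subsection*{Superexponential Equivalence}
For random variables $Y=(Y_n)$ and $\gamma>0$, put
\[
[Y]_\gamma=\limsup_{n\to\infty}\frac1{\gamma n}\log\EE\big[e^{\gamma n|Y_n|}\big],
\qquad\text{so that}\qquad [Y+Y']_\gamma\le[Y]_{2\gamma}+[Y']_{2\gamma}.
\]
We write $Y\simeq Y'$ if $[Y-Y']_\gamma=0$ for all $\gamma>0$. If $Y\simeq y$ for a constant $y$, then $n^{-1}\log\EE[e^{nY_n}]\to y$. If the $Y_n(s)$ are uniformly bounded and $Y(s)\simeq0$ for each $s$, then $\int_0^tY(s)\,ds\simeq0$, by H\"older's inequality and dominated convergence.

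\section{Harmonic chains and main results}\label{sec:main}

\subsection{The microscopic model}
Fix $c>0$. A configuration is a map $\eta:\ZZ\to\RR^d$. We treat two models together.
\begin{enumerate}
\item[(M)] \emph{Momentum exchange.} Here $d=2$, $\eta(x)=(r_x,p_x)$, and $\dot r_x=c(p_{x+1}-p_x)$, $\dot p_x=c(r_x-r_{x-1})$. The momenta $p_x$ and $p_{x+1}$ are exchanged at rate one.
\item[(V)] \emph{Volume exchange.} Here $d=1$ and $\dot\eta(x)=\frac c2(\eta(x+1)-\eta(x-1))$. The values $\eta(x)$ and $\eta(x+1)$ are exchanged at rate one.
\end{enumerate}
Other exchange rates reduce to this one by a change of time. In both models the deterministic part reads $\dot\eta=A\eta$ with $A$ antisymmetric. The exchanges are driven by independent Poisson clocks, and the clock of the bond $(x,x+1)$ applies the reflection
\[
\sigma_x=1-e_xe_x^\top,\qquad e_x=(\delta_x-\delta_{x+1})\otimes\mathbf e,
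\]
where $\mathbf e=(0,1)$ for (M) and $\mathbf e=1$ for (V). The energy of site $x$ is $\mathcal E_t(x)=\frac12|\eta_t(x)|^2$.

The dynamics can be built pathwise. The clocks that have not rung by time $t$ cut $\ZZ$ into finite intervals, and almost surely the one containing $x$ has length $O(\log(2+|x|))$. Hence the exchanges alone define permutation operators $\Pi_s$, $s\le t$, which together with their inverses are uniformly bounded on each polynomially weighted $\ell^2$ space. Put $U_t=\Pi_t\tilde U_t$, where $\frac d{dt}\tilde U_t=\Pi_t^\top A\Pi_t\tilde U_t$ and $\tilde U_0=1$. Then $U_t$ is orthogonal on $\mathfrak h$ and bounded on the weighted spaces, and $\eta_t=U_t\eta_0$.

In the \emph{local Gibbs state} with temperatures $(T_x)$, the components of $\eta_0$ are centred Gaussian variables, independent of each other and of the clocks, and those of $\eta_0(x)$ have variance $T_x$.

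\subsection{Fractional Operators}
The $d$ sound velocities $c_\alpha$ are $\pm c$ for (M) and $-c$ for (V). A sound mode of wave number $\kappa/\sqrt n$ has signed mean free path $n\ell_\alpha(\kappa)$, where $\ell_\alpha(\kappa)=dc_\alpha/(2\kappa^2)$. Define a measure $\mu$ on $\RR\setminus\{0\}$ by
\begin{equation}\label{eq:mu}
\int\Phi(\ell)\,\mu(d\ell)=\frac2{d^2}\sum_\alpha\int_\RR\kappa^2\,\Phi(\ell_\alpha(\kappa))\,\frac{d\kappa}{2\pi}.
\end{equation}
Its density is $\frac{c^{3/2}}{4\pi}|\ell|^{-5/2}$ for (M) and $\frac{(c/2)^{3/2}}{\pi}|\ell|^{-5/2}\mathbf 1_{\ell<0}$ for (V). Let
\[
R_\ell a(u)=\int_0^\infty e^{-y}a(u+\ell y)\,dy,\qquad
\LL a=\int(R_\ell a-a-\ell a')\,\mu(d\ell).
\]
Thus $R_\ell=(1-\ell\partial_u)^{-1}$. The operator $\LL$ generates a centred $3/2$-stable process $(\cX_s)$, with $E[e^{i\xi\cX_s}]=e^{-s\psi(\xi)}$ and
\begin{equation}\label{eq:psi}
\psi(\xi)=\int\frac{\xi^2\ell^2}{1-i\xi\ell}\,\mu(d\ell)=\Big|\frac{c\,\xi}2\Big|^{3/2}\times
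\begin{cases}1&\text{for (M)},\\ e^{-i\frac\pi4\operatorname{sgn}\xi}&\text{for (V)}.\end{cases}
\end{equation}
From $|y|=\frac1\pi\int\xi^{-2}(1-\cos\xi y)\,d\xi$ one finds $E[\cX_s^+]=\frac{\Gamma(1/3)}{\pi}\operatorname{Re}\,(s\psi(1))^{2/3}$. We set
\[
\mathfrak c:=d\,E[\cX_1^+]=\frac{c\,\Gamma(1/3)}\pi\ \text{ for (M)},\qquad
\mathfrak c=\frac{\sqrt3\,c\,\Gamma(1/3)}{4\pi}\ \text{ for (V)}.
\]

\subsection{The Macroscopic Equations}
Let $\rho$ (the temperature) and $h=O(\omega)$ (the conjugate field) be series with coefficients in $\mathscr B$. For $\ell\ne0$ there are unique series $f_\ell=O(\omega)$ and $g_\ell$, with coefficients in $\mathscr B$, such that
\begin{equation}\label{eq:fg}
f_\ell-\ell f_\ell'=\ell h'+\rho f_\ell^2,\qquad g_\ell+\ell g_\ell'=\rho+2\rho f_\ell g_\ell .
\end{equation}
They are found order by order by applying $R_{\ell}$ and $R_{-\ell}$. For coefficients in $\mathscr A$, the Hamiltonian is
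\begin{equation}\label{eq:ham}
\mathcal H(h,\rho)=\langle\rho,b\rangle,\qquad b=\int(f_\ell-\ell h')\,\mu(d\ell).
\end{equation}

\begin{definition}
Fix $t>0$. The \emph{MFT problem} with data $(T,F,V)$ is the following system on $[0,t]\times\RR$, for series $h=O(\omega)$ and $\rho$:
\begin{equation}\label{eq:mft}
\left\{\begin{aligned}
\partial_sh&=-\int\big(f_\ell-\ell h'+g_\ell f_\ell^2\big)\mu(d\ell)-\omega V_s,&\qquad h_t&=\omega F,\\
\partial_s\rho&=\int\ell\,(\rho-g_\ell)'\,\mu(d\ell),&\rho_0&=\frac T{1-Th_0}.
\end{aligned}\right.
\end{equation}
\end{definition}

These are Hamilton's equations for $\mathcal H$, with a source; see the proof of Lemma \ref{lem:var}.

\begin{proposition}\label{prop:wp}
Let $\mathscr X$ be one of $\mathscr A,\mathscr D,\mathscr B$. Let $T,F\in\mathscr X$ and $V\in C([0,t],\mathscr X)$. Then \eqref{eq:mft} has a unique solution with coefficients in $C^1([0,t],\mathscr X)$, and $\rho^{(0)}_s=e^{s\LL^*}T$. The same holds if $F$ is a series with coefficients in $\mathscr X$.
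\end{proposition}

\begin{theorem}[Lax Pair]\label{thm:lax}
Let $(h,\rho)$ solve \eqref{eq:mft} with $V=0$, and let $\zeta\in i\RR$. Put
\[
S=S(h,\rho)=\begin{pmatrix}1+h\rho&-\rho\\ h+h^2\rho&-h\rho\end{pmatrix},\quad
S_\ell=S(h+f_\ell,g_\ell),\quad
M=\int\zeta\ell\Big(\frac{S_\ell}{1-\zeta\ell}-S\Big)\mu(d\ell).
\]
Then $\zeta\,\partial_sS+M'+\zeta[S,M]=0$. In other words, the equations $\Psi'=-\zeta S\Psi$ and $\partial_s\Psi=M\Psi$ are compatible.
\end{theorem}

\subsection{The Dynamical Generating Function}
We call the data \emph{admissible} if $T,F\in\mathscr B$, $T\ge0$, $V\in C_c^\infty([0,t]\times\RR)$, and there is $R$ such that on each of the half-lines $\{u>R\}$ and $\{u<-R\}$ one of the functions $T$, $F$ vanishes identically. For $j\ge1$ we then set
\[
\mathfrak m_j(T,F,V)=\langle F,\rho_t^{(j-1)}\rangle+\int_0^t\langle V_s,\rho_s^{(j-1)}\rangle\,ds .
\]
The first integral converges by Proposition \ref{prop:mom} below.

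\begin{theorem}\label{thm:mft}
Let the data be admissible, with $\|T\|_\infty\big(\|F\|_\infty+\int_0^t\|V_s\|_\infty ds\big)<1$. Start the chain from the local Gibbs state with temperatures $T(x/n)$. Then
\[
\lim_{n\to\infty}\frac1n\log\EE\exp\Big\{\sum_xF(\tfrac xn)\,\mathcal E_{tn^{3/2}}(x)+\int_0^t\sum_xV_s(\tfrac xn)\,\mathcal E_{sn^{3/2}}(x)\,ds\Big\}
=\frac d2\sum_{j\ge1}\frac{\mathfrak m_j(T,F,V)}{j}.
\]
\end{theorem}

For compactly supported data, the last sum is the action \eqref{eq:action} of the solution of \eqref{eq:mft}, evaluated at $\omega=1$.

\subsection{Large Deviations of the Current}
Start now from the local Gibbs state with temperature $T_->0$ on $\{x\le0\}$ and $T_+>0$ on $\{x\ge1\}$. Let $P_-$ and $P_+$ be the projections of $\mathfrak h$ onto these half-lines. Let $Q_t$ be the net energy that crosses the bond $(0,1)$ from left to right during $[0,t]$, through both the deterministic flow and the exchanges. Put
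\[
\omega_\lambda=\lambda(T_--T_+)+\lambda^2T_-T_+,\qquad\mathcal I=(-1/T_+,\,1/T_-).
\]
Since $1-\omega_\lambda=(1-\lambda T_-)(1+\lambda T_+)$, we have $\omega_\lambda<1$ exactly on $\mathcal I$. The main result of the paper is the following.

\begin{theorem}[Current Large Deviations Principle]\label{thm:ldp}
For both models and every $\lambda\in\mathcal I$,
\[
\lim_{t\to\infty}t^{-2/3}\log\EE\big[e^{\lambda Q_t}\big]=\Lambda(\lambda):=\frac{\mathfrak c}2\Li_{4/3}(\omega_\lambda)
=-\frac{\mathfrak c}{2\Gamma(4/3)}\int_0^\infty\log\big(1-\omega_\lambda e^{-k^3}\big)\,dk .
\]
Moreover, $t^{-2/3}Q_t$ satisfies an LDP on $\RR$ with speed $t^{2/3}$ and good rate function
\[
I(q)=\sup_{\lambda\in\mathcal I}\{\lambda q-\Lambda(\lambda)\}.
\]
\end{theorem}

The invariance of $\omega_\lambda$ under $\lambda\mapsto1/T_--1/T_+-\lambda$ gives the fluctuation relation $I(-q)-I(q)=q\,(1/T_+-1/T_-)$. Theorem \ref{thm:ldp} rests on a limit theorem for the \emph{transmission operator}
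\[
\cT_t=P_-U_t^\top P_+U_tP_-,\qquad0\le\cT_t\le1 .
\]

\begin{theorem}[Transmission Eigenvalues]\label{thm:eig}
Let $n=t^{2/3}$. If $\phi(\tau)=\tau\phi_1(\tau)$ with $\phi_1\in C([0,1])$, then
\[
\frac1n\tr\phi(\cT_t)\simeq\frac{\mathfrak c}{\Gamma(4/3)}\int_0^\infty\phi\big(e^{-k^3}\big)\,dk .
\]
\end{theorem}

The last statement describes where the transferred heat is found. Let $\varsigma=\min\{j\in\mathbb N:\cX_j>0\}$ be the first ladder epoch of the stable random walk $(\cX_j)_{j\ge1}$.

\begin{theorem}[Tilted Temperature Profile]\label{thm:profile}
Let $n=t^{2/3}$, let $\lambda\ne0$ satisfy $|\omega_\lambda|<1$, and let $a\in C_c^\infty((0,\infty))$. Then
\[
\lim_{t\to\infty}\frac{\EE\big[e^{\lambda Q_t}\frac1n\sum_xa(\frac xn)\mathcal E_t(x)\big]}{\EE[e^{\lambda Q_t}]}
=\frac d2\int_0^\infty a(u)\Big\{T_++\Big(T_++\frac1\lambda\Big)\frac{E[\omega_\lambda^\varsigma\,;\,\cX_\varsigma>u]}{1-E[\omega_\lambda^\varsigma]}\Big\}du .
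\]
\end{theorem}

\begin{remark}
The proof gives $\Lambda=\frac d2\sum_{j\ge1}j^{-2}\omega_\lambda^j\,E[\cX_j^+]$ for $|\omega_\lambda|<1$. With a Brownian motion in place of $\cX$, this expression becomes the diffusive formula of \cite{DG09b}.
\end{remark}

\begin{remark}
The LDP for the current is complete. For whole trajectories of the energy, Theorem \ref{thm:mft} gives the generating function only in the stated range, and we do not claim a full path LDP. The proofs use that the interaction is harmonic and that the initial state is Gaussian.
\end{remark}

\section{The Macroscopic Equations}\label{sec:macro}

\subsection{Proof of Proposition \ref{prop:wp}}
The operator $R_\ell$ contracts every seminorm of $\mathscr X$, and $R_\ell-1=\ell\partial_uR_\ell$. By induction on the order, \eqref{eq:fg} gives, in every seminorm,
\begin{equation}\label{eq:fgb}
f_\ell,\ g_\ell-\rho=O(1\wedge|\ell|),\qquad f_\ell-\ell h'=\ell f_\ell'+\rho f_\ell^2=O(|\ell|\wedge\ell^2).
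\end{equation}
Hence the $\mu$-integrals in \eqref{eq:ham}, \eqref{eq:mft} and Theorem \ref{thm:lax} converge. Using \eqref{eq:fg} once more, we rewrite \eqref{eq:mft} as
\[
(\partial_s+\LL)h=-\omega V-\int\big\{R_\ell(\rho f_\ell^2)+g_\ell f_\ell^2\big\}\mu(d\ell),\qquad
(\partial_s-\LL^*)\rho=-2\int\ell\,R_{-\ell}(\rho f_\ell g_\ell)'\,\mu(d\ell).
\]
At order $j$, the first right-hand side involves only $h^{(i)}$ and $\rho^{(i)}$ with $i<j$. The second one and the initial condition involve these coefficients and $h^{(j)}$. Duhamel's formula therefore determines $\rho^{(0)},h^{(1)},\rho^{(1)},h^{(2)},\dots$ in turn, and uniquely. \qed

\medskip
The construction has three consequences.
\begin{enumerate}[(P1)]
\item Each coefficient of the solution is a polynomial in the data. Multiplying functions $F$ and $V$ by the same constant amounts to multiplying $\omega$ by it.
\item If $T^L\to T$ and $F^L\to F$ pointwise while staying bounded in $\mathscr B$, then the coefficients of the solutions converge in the same sense. Indeed, this kind of convergence passes to derivatives and products, and to all the integrals above by dominated convergence.
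\item Let $\mathscr X=\mathscr D$ and $V=0$. Evaluation at $\pm\infty$ is a continuous algebra morphism that vanishes on derivatives. So $f_\ell(\pm\infty)=0$ and $g_\ell(\pm\infty)=\rho(\pm\infty)$, and the values $h_s(\pm\infty)$, $\rho_s(\pm\infty)$ do not depend on $s$.
\end{enumerate}

\subsection{The action}
For data in $\mathscr A$, define the series
\begin{equation}\label{eq:action}
\mathfrak F_t(T,F,V)=-\int\log(1-Th_0)\,du+\int_0^t\big\{\langle\rho_s,\partial_sh_s+\omega V_s\rangle+\mathcal H(h_s,\rho_s)\big\}\,ds .
\end{equation}

\begin{lemma}\label{lem:var}
The derivative of the action with respect to the data is
\[
\delta\mathfrak F_t=\omega\langle\rho_t,\delta F\rangle+\omega\int_0^t\langle\rho_s,\delta V_s\rangle\,ds+\Big\langle\frac{h_0}{1-Th_0},\delta T\Big\rangle .
\]
If $F$ does not depend on $\omega$, then $j\,\mathfrak F_t^{(j)}=\mathfrak m_j$.
\end{lemma}

\begin{proof}
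By \eqref{eq:fg}, $(1-\ell\partial_u-2\rho f_\ell)\delta f_\ell=\ell\,\delta h'+f_\ell^2\,\delta\rho$ and $(1+\ell\partial_u-2\rho f_\ell)g_\ell=\rho$. Hence $\langle\rho,\delta f_\ell\rangle=\langle g_\ell,\ell\,\delta h'+f_\ell^2\,\delta\rho\rangle$, and
\[
\delta\mathcal H=\int\big\{\langle\delta\rho,f_\ell-\ell h'+g_\ell f_\ell^2\rangle+\langle\ell(\rho-g_\ell)',\delta h\rangle\big\}\mu(d\ell)
=-\langle\delta\rho,\partial_sh+\omega V\rangle+\langle\partial_s\rho,\delta h\rangle .
\]
So the variation of the integrand in \eqref{eq:action} is $\partial_s\langle\rho,\delta h\rangle+\omega\langle\rho,\delta V\rangle$. The variation of the first term is $\langle\rho_0,\delta h_0\rangle+\langle h_0/(1-Th_0),\delta T\rangle$. Adding them gives the formula. The last claim is Euler's identity, since $\mathfrak F^{(j)}_t$ is homogeneous of degree $j$ in $(F,V)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lax}}
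Put
\[
N_h=\begin{pmatrix}1&0\\h&1\end{pmatrix},\qquad\Omega(\rho;x,y)=\begin{pmatrix}\rho x&-y\\x&-\rho x\end{pmatrix}.
\]
Then $N_h^{-1}S(h+f,g)N_h=S(f,g)$. Multiplying $2\times2$ matrices, we find for $\partial=\partial_u$ or $\partial_s$
\begin{align}
N_h^{-1}\,\partial S(h,\rho)\,N_h&=\Omega(\rho;\partial h,\partial\rho),\label{eq:alg1}\\
N_h^{-1}\,[S(h+f,g),S(h,\rho)]\,N_h&=\Omega(\rho;\,f+gf^2,\,\rho-g+2\rho fg).\label{eq:alg2}
\end{align}
Exchange the roles of the two matrices in \eqref{eq:alg2} and use \eqref{eq:fg}:
\[
N_{h+f_\ell}^{-1}[S_\ell,S]N_{h+f_\ell}=\Omega(g_\ell;\,f_\ell-\rho f_\ell^2,\,\rho-g_\ell+2\rho f_\ell g_\ell)=\ell\,\Omega\big(g_\ell;(h+f_\ell)',g_\ell'\big).
\]
By \eqref{eq:alg1}, this says that $\ell S_\ell'=[S_\ell,S]$. Consequently
\[
N_h^{-1}\,\ell(S-S_\ell)'\,N_h=\Omega\big(\rho;\,\ell h'-f_\ell-g_\ell f_\ell^2,\,\ell(\rho-g_\ell)'\big),
\]
and \eqref{eq:mft} with $V=0$ becomes $\partial_sS=\int\ell(S-S_\ell)'\mu(d\ell)$. Therefore $\zeta\partial_sS+M'+\zeta[S,M]$ is the $\mu$-integral of
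\[
\zeta\ell\,S_\ell'\Big(-1+\frac1{1-\zeta\ell}-\frac{\zeta\ell}{1-\zeta\ell}\Big)=0 .
\]
This proves the theorem. \qed

\section{The Dynamical Generating Function}\label{sec:micro}

\subsection{Evolution of quadratic forms}
Write $\sU_s=U_{sn^{3/2}}$. For a bounded sequence $a$, let $\sD(a)$ be the multiplication by $a$, and let $\sE(a)=\sum_xa_xe_xe_x^\top$. A function $a$ on $\RR$ is identified with the sequence $a_x=a(x/n)$. Put $B=\sE(1)$ and $K=A-B$, and note that $0\le B\le4$. For symmetric $X$,
\begin{equation}\label{eq:w}
\sigma_xX\sigma_x-X=-e_xw_x(X)^\top-w_x(X)e_x^\top,\qquad w_x(X):=Xe_x-\tfrac12\langle e_x,Xe_x\rangle e_x .
\end{equation}
We have $\EE[U_t^\top XU_t]=e^{t\cL}X$, where
\[
\cL X=A^\top X+XA+\sum_x(\sigma_xX\sigma_x-X)=\cK X+\sum_x\langle e_x,Xe_x\rangle e_xe_x^\top,\qquad\cK X:=K^\top X+XK.
\]
In particular $e^{t\cL}$ contracts $\|\cdot\|$ and $\|\cdot\|_2$. Since $w_x(X)\perp e_x$ and $|e_x|^2=2$,
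\begin{equation}\label{eq:dir}
\mathfrak D(X):=\sum_x|w_x(X)|^2=-\tfrac12\tr(X\cL X),\qquad\int_0^\infty\mathfrak D(e^{t\cL}X)\,dt\le\tfrac14\|X\|_2^2 .
\end{equation}
Error terms will be measured by
\[
\|X\|_*=\frac1n\sup\big\{|\tr(XG)|:\ G\text{ of finite rank},\ \|G\|\le1,\ \|G\|_2^2\le n\big\}\le\min\Big\{\frac{\|X\|_1}n,\frac{\|X\|_2}{\sqrt n}\Big\}.
\]
The next three propositions are proved in Appendices \ref{app:corr}, \ref{app:smooth} and \ref{app:tail}.

\begin{proposition}[Corrector]\label{prop:corr}
Let $h=O(\omega)$ and $\rho$ have coefficients in $C^1([0,t],\mathscr A)$, and let $b$ be as in \eqref{eq:ham}. There are deterministic series $W_s=O(\omega)$ of symmetric operators such that $H_s=\sD(h_s)+W_s$ and $w_x=w_x(H_s)$ have the following properties. The bounds are uniform in $s$, and the limits hold for each $s$.
\begin{enumerate}[i)]
\item $\|W_s\|\lesssim1$ and $\|W_s\|_2^2+\|\partial_sW_s\|_2^2\lesssim n^{1/2}$.
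\item $\sup_x|w_x|^2\lesssim n^{-3/2}$, $\ \sum_x|w_x|^2\lesssim n^{-1/2}$ and $\ \sum_x|w_{x+1}-w_x|^2\lesssim n^{-1}$.
\item $\lim_{R\to\infty}\limsup_{n}\sup_{|x|>Rn}n^{3/2}|w_x|^2=0$.
\item $\big\|n^{3/2}\big\{\cL H_s+2\sum_x\rho_s(\frac xn)w_xw_x^\top\big\}-\frac d2\sE(b_s)\big\|_*$ is bounded and tends to $0$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Smoothing]\label{prop:smooth}
Let $\delta>0$. Let $a=a^n$ be sequences with $\sum a_x^2\lesssim n$ and $\sum(a_{x+1}-a_x)^2=o(n)$, and put $\bar a(u)=a_{\lfloor nu\rfloor}$. Then, for $\phi=\sD(a)$ and for $\phi=\frac d2\sE(a)$,
\[
\big\|e^{\delta n^{3/2}\cL}\phi-\sD(e^{\delta\LL}\bar a)\big\|_2=o(\sqrt n).
\]
\end{proposition}

\begin{proposition}[Long-distance transport]\label{prop:tail}
Let $\chi$ be smooth with $\chi'$ compactly supported. For $L\ge1$ put
\[
\mathcal N_L=\frac1n\sup_{s\le t}\sum_{x,y}|\sU_s(x,y)|^2\Big(\chi\big(\tfrac x{Ln}\big)-\chi\big(\tfrac y{Ln}\big)\Big)^2 .
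\]
Then $[\mathcal N_L]_\gamma\le C_\gamma L^{-1/2}$ for every $\gamma>0$.
\end{proposition}

We shall also use the standard exponential bound for a martingale $\mathcal M$ that starts from $0$, has jumps bounded by $C_0$, and has predictable bracket bounded by a constant $v$:
\begin{equation}\label{eq:mart}
\EE\exp\big\{\gamma\sup|\mathcal M|\big\}\le8\exp\big\{\gamma^2e^{\gamma C_0}v\big\},\qquad\gamma>0.
\end{equation}

\subsection{Dynkin's martingales}
Until Section \ref{sec:general}, $T\ge0$ is smooth with compact support, $V\in C([0,t],\mathscr A)$, and $F$ is a series with coefficients in $\mathscr A$. Let $(h,\rho)$ solve \eqref{eq:mft}, and let $H_s$ be given by Proposition \ref{prop:corr}.

The operator $\Xi_s=\sU_s\sD(\sqrt T)$ has norm $O(1)$ and rank $O(n)$. For a series $X=O(\omega)$ of bounded symmetric operators, define
\begin{gather*}
Z_s(X)=\Xi_s^\top X\Xi_s+\omega\int_0^s\Xi_r^\top\sD(V_r)\Xi_r\,dr,\\
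\cF_s(X)=-\tr\log(1-Z_s(X)),\qquad G_s(X)=\Xi_s(1-Z_s(X))^{-1}\Xi_s^\top .
\end{gather*}
With $G=G_s(X)$, we have
\begin{equation}\label{eq:taylor}
\cF_s(X+Y)=\cF_s(X)+\sum_{j\ge1}\frac1j\tr\big((GY)^j\big),\qquad G_s(X+Y)=\sum_{j\ge0}G(YG)^j .
\end{equation}
From now on $G_s=G_s(H_s)$. Its coefficients are symmetric, of norm $O(1)$ and of rank $O(n)$, for every realization of the clocks. By \eqref{eq:taylor} and Proposition \ref{prop:corr} i),
\begin{equation}\label{eq:dropW}
|\cF_s(H_s)-\cF_s(\sD(h_s))|+\|G_s-G_s(\sD(h_s))\|_1\lesssim\sqrt n\,\|W_s\|_2\lesssim n^{3/4}.
\end{equation}

The process $\Xi_s$ takes values in the Hilbert--Schmidt operators. It has drift $n^{3/2}A\Xi_s$ and jumps to $\sigma_x\Xi_s$ at rate $n^{3/2}$. The coefficients of $\cF_s$ and $G_s$ are polynomials in $\Xi_s$ and in the time integral above, so It\^o's formula applies. A jump at $x$ turns $\cF_s(H_s)$ into $\cF_s(\sigma_xH_s\sigma_x)$. Set
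\[
Y_s=\partial_sH_s+n^{3/2}\cL H_s+\omega\,\sD(V_s),
\]
and note that $\|Y_s\|_*\lesssim1$ by Proposition \ref{prop:corr}. From \eqref{eq:w} and \eqref{eq:taylor} we get
\begin{equation}\label{eq:dynkin}
\begin{split}
\cF_t(H_t)={}&\cF_0(H_0)+\mathcal M_t+\int_0^t\tr(G_sY_s)\,ds\\
&+n^{3/2}\int_0^t\sum_x\Big\{\langle e_x,G_se_x\rangle\langle w_x,G_sw_x\rangle+\langle e_x,G_sw_x\rangle^2+O(|w_x|^3)\Big\}ds .
\end{split}
\end{equation}
Here $\mathcal M$ is a martingale whose jump at $x$ is $-2\langle e_x,G_{s-}w_x\rangle+O(|w_x|^2)$.

\subsection{Superexponential replacement lemmas}
We want to replace $\frac12\langle e_x,G_se_x\rangle$ by $\rho_s(x/n)$ in \eqref{eq:dynkin}. The first step moves a rough test operator backwards in time.

\begin{lemma}\label{lem:memory}
Let $\Phi_s$ be deterministic sets of symmetric operators, depending measurably on $s$. Assume that, uniformly in $s$, they have at most $e^{o(n)}$ elements, and that these satisfy $\|\phi\|\lesssim1$ and $\|\phi\|_2^2\lesssim n$. For $0<\delta<1\wedge t$ put
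\[
\Delta_s=\frac1n\max_{\phi\in\Phi_s}\Big|\tr(G_s\phi)-\tr\big(G_{s-\delta}\,e^{\delta n^{3/2}\cL}\phi\big)\Big| .
\]
If $\gamma\delta\le1$, then $\big[\int_\delta^t\Delta_s\,ds\big]_\gamma\le C(\sqrt\delta+\gamma\delta)$, with $C$ independent of $\gamma$ and $\delta$.
\end{lemma}

\begin{proof}
For $r\in[s-\delta,s]$ let $\phi_r=e^{(s-r)n^{3/2}\cL}\phi$. A jump at $x$ turns $\tr(G_r\phi_r)$ into $\tr\big(G_r(\sigma_xH_r\sigma_x)\,\sigma_x\phi_r\sigma_x\big)$. Since $\partial_r\phi_r+n^{3/2}\cL\phi_r=0$, the drift of this process is, by \eqref{eq:taylor},
\[
\tr(G_r\phi_rG_rY_r)+n^{3/2}\sum_xO\big(|w_x(\phi_r)|\,|w_x|+|w_x|^2\big).
\]
By \eqref{eq:dir}, $n^{3/2}\int\mathfrak D(\phi_r)\,dr\lesssim n$. By Proposition \ref{prop:corr} ii), $n^{3/2}\int\mathfrak D(H_r)\,dr\lesssim\delta n$. So the integrated drift is $O(\sqrt\delta\,n)$, by the Cauchy--Schwarz inequality. The martingale part has jumps $O(|w_x(\phi_r)|+|w_x|)$, which are bounded, and its bracket is $O(n)$.

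Let $m_s$ be the maximum over $\phi\in\Phi_s$ of the modulus of this martingale at time $s$. By \eqref{eq:mart} and a union bound, the conditional expectation of $e^{\gamma\delta m_s}$, given the clocks up to the macroscopic time $s-\delta$, is at most $\exp\{C\gamma^2\delta^2n+o(n)\}$. Jensen's inequality and successive conditioning give
\[
\EE\exp\Big\{\gamma\int_\delta^tm_s\,ds\Big\}\le\frac1\delta\int_0^\delta\EE\prod_{\substack{i\ge1\\ s+i\delta\le t}}e^{\gamma\delta m_{s+i\delta}}\,ds\le\exp\{Ct\gamma^2\delta n+o(n)\}.\qedhere
\]
\end{proof}

Partition $\ZZ$ into blocks $I$ of length $\lfloor n^{1/8}\rfloor$.

\begin{lemma}\label{lem:repl}
\begin{enumerate}[i)]
\item For $a\in C([0,t],\mathscr A)$, $\ \frac1n\int_0^t\tr\big(G_s\{\frac d2\sE(a_s)-\sD(a_s)\}\big)\,ds\simeq0$.
\item Fix $j$. Suppose that $\frac1{dn}\tr(G_s^{(j)}\sD(a))\simeq\langle a,\rho_s^{(j)}\rangle$ for all $s\in(0,t]$ and $a\in\mathscr A$. Then, for every $R$,
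\[
\int_0^t\frac1n\sum_{I\subset[-Rn,Rn]}\Big|\sum_{x\in I}\Big(\tfrac12\langle e_x,G^{(j)}_se_x\rangle-\rho_s^{(j)}(\tfrac xn)\Big)\Big|\,ds\simeq0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both integrands are bounded, so the interval $[0,\delta]$ contributes $O(\delta)$.

For i), apply Lemma \ref{lem:memory} to the single operator $\phi=\frac d2\sE(a_s)-\sD(a_s)$. By Proposition \ref{prop:smooth}, $\|e^{\delta n^{3/2}\cL}\phi\|_*\to0$. Then let $\delta\to0$.

For ii), we drop the superscript $(j)$. The integrand is the maximum of
\[
\frac1{dn}\tr\big(G_s\tfrac d2\sE(a)\big)-\frac1n\sum_xa_x\rho_s(\tfrac xn)
\]
over the sequences $a$ that equal a constant $\pm1$ on each block $I\subset[-Rn,Rn]$ and vanish elsewhere. There are $e^{o(n)}$ of them. Any choice of one such sequence for each $n$ satisfies the hypotheses of Proposition \ref{prop:smooth}, so its conclusion holds uniformly in $a$. Together with Lemma \ref{lem:memory}, this allows us to replace the first term by $\frac1{dn}\tr(G_{s-\delta}\sD(e^{\delta\LL}\bar a))$, with an error that vanishes in $[\cdot]_\gamma$ as $\delta\to0$.

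The functions $\bar a$ are bounded by one and supported in a fixed interval. Hence, for fixed $\delta$, the functions $e^{\delta\LL}\bar a$ lie in a compact subset of the Sobolev space $H^1(\RR)$. Moreover, $\|\sD(v)\|_*\lesssim\|v\|_{H^1}$. Using a finite net of this compact set made of functions in $\mathscr A$, we deduce from the hypothesis that
\[
\max_a\Big|\frac1{dn}\tr\big(G_{s-\delta}\sD(e^{\delta\LL}\bar a)\big)-\langle\bar a,e^{\delta\LL^*}\rho_{s-\delta}\rangle\Big|\simeq0 .
\]
Finally, $\langle\bar a,e^{\delta\LL^*}\rho_{s-\delta}\rangle=\frac1n\sum a_x\rho_s(\frac xn)+O(\delta)+o(1)$. Integrate in $s$ and let $\delta\to0$.
\end{proof}

\subsection{Compactly supported temperatures}

\begin{proposition}\label{prop:compact}
We have $\frac1{dn}\cF_t(\sD(\omega F))\simeq\mathfrak F_t(T,F,V)$.
\end{proposition}

\begin{proof}
We prove this modulo $\omega^{m+1}$, for all $t$, $F$ and $V$, by induction on $m$. For $m=0$ both sides vanish. Let $m\ge1$, and assume the statement modulo $\omega^m$.

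\emph{Step 1: the lower orders of $G_s$.} The restriction of $(h,\rho)$ to $[0,s]$ solves the MFT problem with final datum $h_s/\omega$. Apply the induction hypothesis to the datum $h_s/\omega+\epsilon a$, with $a\in\mathscr A$. At each order, both sides are polynomials in $\epsilon$ of bounded degree. Their derivatives at $\epsilon=0$ are thus a fixed linear combination of finitely many values. By \eqref{eq:taylor}, Lemma \ref{lem:var} and \eqref{eq:dropW},
\begin{equation}\label{eq:ih}
\frac1{dn}\tr\big(G_s^{(j)}\sD(a)\big)\simeq\langle a,\rho_s^{(j)}\rangle\qquad\text{for }j\le m-2 .
\end{equation}

\emph{Step 2: the negligible terms in \eqref{eq:dynkin}.} Let $w_I$ be the average of $w_x$ over the block $I$. By Proposition \ref{prop:corr} ii),
\begin{equation}\label{eq:block}
\sum_I\sum_{x\in I}|w_x-w_I|^2\lesssim n^{-3/4},\qquad\sum_I|w_I|^2\lesssim n^{-5/8}.
\end{equation}
Since $B\le4$, we have $\sum_{x}|\langle e_x,G_sw_I\rangle|^2\lesssim|w_I|^2$. Therefore
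\[
\sum_x|\langle e_x,G_sw_x\rangle|^2\lesssim n^{-5/8},\qquad\text{and also}\qquad\sum_x|w_x|^3\lesssim n^{-5/4}.
\]
So the last two terms in \eqref{eq:dynkin} contribute $O(n^{7/8})$, and the bracket of $\mathcal M$ is $O(n^{7/8})$. By \eqref{eq:mart}, $\mathcal M_t/n\simeq0$.

\emph{Step 3: replacement.} We claim that, modulo $\omega^{m+1}$,
\begin{equation}\label{eq:step3}
\sqrt n\int_0^t\sum_x\Big(\langle e_x,G_se_x\rangle-2\rho_s(\tfrac xn)\Big)\langle w_x,G_sw_x\rangle\,ds\simeq0 .
\end{equation}
Since $w_x=O(\omega)$, only the orders $j\le m-2$ of the first factor occur. By \eqref{eq:block}, replacing $w_x$ by $w_I$ costs $O(n^{-1/8})$. After this replacement the integrand is bounded by a constant times
\[
\sum_{j\le m-2}\frac1n\sum_In^{3/2}|w_I|^2\,\Big|\sum_{x\in I}\Big(\tfrac12\langle e_x,G_s^{(j)}e_x\rangle-\rho_s^{(j)}(\tfrac xn)\Big)\Big| .
\]
The weights $n^{3/2}|w_I|^2$ are bounded. The blocks inside $[-Rn,Rn]$ are therefore handled by Lemma \ref{lem:repl} ii) and \eqref{eq:ih}. For the other blocks we use $\sum_x(|\langle e_x,G_se_x\rangle|+|\rho_s(\frac xn)|)\lesssim n$ and Proposition \ref{prop:corr} iii), and we let $R\to\infty$. This proves \eqref{eq:step3}.

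\emph{Step 4: conclusion.} Note that $\sum_x2\rho_s(\frac xn)\langle w_x,G_sw_x\rangle=\tr\big(G_s\,2\sum_x\rho_s(\frac xn)w_xw_x^\top\big)$. Combine \eqref{eq:dynkin} with Steps 2 and 3, Proposition \ref{prop:corr} i) and iv), Lemma \ref{lem:repl} i) and \eqref{eq:dropW}. Modulo $\omega^{m+1}$,
\[
\frac1{dn}\cF_t(\sD(h_t))\simeq\frac1{dn}\cF_0(\sD(h_0))+\int_0^t\frac1{dn}\tr\big(G_s\,\sD(\partial_sh_s+\omega V_s+b_s)\big)\,ds .
\]
The first term on the right is a Riemann sum for $-\int\log(1-Th_0)$. By \eqref{eq:mft},
\[
\partial_sh+\omega V+b=-\int g_\ell f_\ell^2\,\mu(d\ell)=O(\omega^2).
\]
So again only the orders $j\le m-2$ of $G_s$ occur. By \eqref{eq:ih}, the second term is equivalent to $\int_0^t\langle\rho_s,\partial_sh_s+\omega V_s+b_s\rangle\,ds$. The sum is \eqref{eq:action}.
\end{proof}

\subsection{Admissible data}\label{sec:general}
For admissible data, keep the notation $\Xi_s=\sU_s\sD(\sqrt T)$ and put
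\[
Z=\Xi_t^\top\sD(F)\Xi_t+\int_0^t\Xi_s^\top\sD(V_s)\Xi_s\,ds,\qquad
\varrho=\|T\|_\infty\Big(\|F\|_\infty+\int_0^t\|V_s\|_\infty\,ds\Big).
\]
Then $\|Z\|\le\varrho$.

\begin{proposition}\label{prop:mom}
For admissible data the following hold.
\begin{enumerate}[i)]
\item $[\|Z\|_1/n]_\gamma<\infty$ for all $\gamma$, and $\frac1{dn}\tr Z^j\simeq\mathfrak m_j(T,F,V)$ for all $j\ge1$.
\item $\frac1{dn}\tr(\sD(a)\Xi_tZ^j\Xi_t^\top)\simeq\langle a,\rho_t^{(j)}\rangle$ for $a\in C_c^\infty(\RR)$ and $j\ge0$.
\item $|\rho_t^{(j)}|\le\varrho^j\,e^{t\LL^*}T$.
\item If $V=0$ and $0\le T,F\le1$, then all coefficients of $h_0/(1-Th_0)$ are bounded by $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $T$ and $F$ have compact support. Then i) is Proposition \ref{prop:compact} combined with Lemma \ref{lem:var}. Differentiating in $F$, as in Step 1 above, gives ii). Item iii) follows from ii), because $\pm\Xi_tZ^j\Xi_t^\top\le\varrho^j\,\Xi_t\Xi_t^\top$. For iv), write $\tr Z^j=\tr\big((\sD(T)\sU_t^\top\sD(F)\sU_t)^j\big)$ and differentiate in $T$ in a direction $0\le a\in C_c^\infty$. The derivative of $\frac1j\tr Z^j$ is at most $\|\sD(a)\|_1$ in modulus. By Lemma \ref{lem:var}, the coefficients of $\langle a,h_0/(1-Th_0)\rangle$ are therefore bounded by $\int a$.

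In general, take a smooth $\vartheta$ with $\mathbf 1_{[-1,1]}\le\vartheta\le\mathbf 1_{[-2,2]}$. Let $T^L=T\,\vartheta(\cdot/L)^2$ and $F^L=F\,\vartheta(\cdot/L)$, and let $Z^L$ be the corresponding operator. Items iii) and iv) pass to the limit $L\to\infty$ by (P2). Since $E|\cX_t|<\infty$, admissibility implies that $|F|\,e^{t\LL^*}T$ is integrable. So iii) and dominated convergence give $\mathfrak m_j(T^L,F^L,V)\to\mathfrak m_j(T,F,V)$.

Enlarge $R$ so that $R\ge1$ and the functions $V_s$ and $a$ are supported in $[-R,R]$. Define
\[
\mathcal O_L=\frac1n\sup_{s\le t}\sum|\sU_s(x,y)|^2,
\]
where the sum runs over $x/n\in\operatorname{supp}F\cup[-R,R]$ and $y/n\in\operatorname{supp}T$ with $\max(|x|,|y|)\ge Ln$. Let $L\ge2R$. Up to a reflection, one point of such a pair lies in $[Ln,\infty)$ and the other in $(-\infty,Ln/2]$. Proposition \ref{prop:tail} thus gives $[\mathcal O_L]_\gamma\le C_\gamma L^{-1/2}$. Since $\mathcal O_0\le\mathcal O_{2R}+CR$, also $[\mathcal O_0]_\gamma<\infty$. The inequality $\|XY\|_1\le\|X\|_2\|Y\|_2$ yields, for any $\epsilon>0$,
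\[
\frac1n\|Z\|_1\lesssim\mathcal O_0,\qquad\frac1n\|Z-Z^L\|_1\lesssim\sqrt{\mathcal O_0\mathcal O_L}\le\epsilon\,\mathcal O_0+\epsilon^{-1}\mathcal O_L .
\]
The same bounds hold for $\Xi_t^\top\sD(a)\Xi_t$ in place of $Z$. Letting $L\to\infty$ and then $\epsilon\to0$ proves i) and ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mft}]
Given the clocks, the exponent is a Gaussian quadratic form, and the conditional expectation is
\[
\det(1-Z)^{-1/2}=\exp\Big\{\frac12\sum_{j\ge1}\frac{\tr Z^j}j\Big\}.
\]
We have $|\tr Z^j|\le\varrho^{j-1}\|Z\|_1$ with $\varrho<1$. So Proposition \ref{prop:mom} i) shows that $\frac1n\sum_j\frac1j\tr Z^j\simeq d\sum_j\frac1j\mathfrak m_j$.
\end{proof}

\section{Inverse Scattering for Step Data}\label{sec:scat}

Take $t=1$ and $V=0$. For $0<\varepsilon\le1$, let $F_\varepsilon$ be smooth with values in $[0,1]$, equal to $0$ on $(-\infty,-\varepsilon]$ and to $1$ on $[\varepsilon,\infty)$. Let $T_\varepsilon=1-F_\varepsilon$. These data are admissible and belong to $\mathscr D$. Let $(h,\rho)$ be the solution of \eqref{eq:mft}. This section proves the following result.

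\begin{proposition}\label{prop:step}
As $\varepsilon\to0$, for $j\ge1$ and $a\in C_c^\infty((0,\infty))$,
\[
\mathfrak m_j(T_\varepsilon,F_\varepsilon,0)\to\frac{E[\cX_j^+]}j,\qquad
\omega\langle a,\rho_1\rangle\to\int_0^\infty a(u)\,\frac{E[\omega^\varsigma;\cX_\varsigma>u]}{1-E[\omega^\varsigma]}\,du .
\]
\end{proposition}

\subsection{The scattering matrix}
Modulo a power of $\omega$, series form a finite-dimensional algebra, so the theory of linear differential equations applies to them. By (P3), $(h_s,\rho_s)$ tends to $(0,1)$ at $-\infty$ and to $(\omega,0)$ at $+\infty$. We have $S=C\mathsf PC^{-1}$, where
\[
\mathsf P=\begin{pmatrix}1&0\\0&0\end{pmatrix},\quad C=\begin{pmatrix}1&\rho\\h&1+h\rho\end{pmatrix},\quad
C_-:=C(-\infty)=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad C_+:=C(+\infty)=\begin{pmatrix}1&0\\\omega&1\end{pmatrix}.
\]
For $\zeta=i\xi$ with $\xi\in\RR$, let $\Theta_s(u,v)$ solve $\partial_u\Theta=-\zeta S(u)\Theta$ with $\Theta(v,v)=1$. As a function of $u$, the matrix $e^{\zeta u\mathsf P}C(u)^{-1}\Theta(u,v)C(v)e^{-\zeta v\mathsf P}$ solves a linear equation with coefficient
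\begin{equation}\label{eq:dyson}
-e^{\zeta u\mathsf P}\,C^{-1}C'\,e^{-\zeta u\mathsf P}.
\end{equation}
This coefficient is integrable and has trace zero. Hence $\Theta$ is bounded uniformly in $u,v,s,\xi$, and the limit
\[
\Sigma_s(\zeta)=\lim_{u\to+\infty,\ v\to-\infty}e^{\zeta u\mathsf P}C_+^{-1}\Theta_s(u,v)C_-e^{-\zeta v\mathsf P}
=:\begin{pmatrix}\mathsf a_s&\mathsf b_s\\-\tilde{\mathsf b}_s&\tilde{\mathsf a}_s\end{pmatrix}
\]
exists and has determinant one.

In \eqref{eq:dyson}, the entry $12$ carries the factor $e^{\zeta u}$ and the entry $21$ the factor $e^{-\zeta u}$. These factors alternate in each term of the Dyson series. It follows that
\begin{equation}\label{eq:supp}
\mathsf a_s(\zeta)=\int_{[0,\infty)}e^{\zeta y}\,m(dy),\qquad\tilde{\mathsf a}_s(\zeta)=\int_{(-\infty,0]}e^{\zeta y}\,\tilde m(dy),
\end{equation}
for some series $m$, $\tilde m$ of finite signed measures. At order $\omega^0$ the matrix $C^{-1}C'$ is strictly upper triangular, so $\mathsf a_s$ and $\tilde{\mathsf a}_s$ are $1+O(\omega)$. Finally $\Sigma_s(0)=C_+^{-1}C_-$, so $\mathsf a_s(0)=1$.

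\begin{lemma}\label{lem:WH}
The entries $\mathsf a=\mathsf a_s$ and $\tilde{\mathsf a}=\tilde{\mathsf a}_s$ do not depend on $s$, and
\begin{equation}\label{eq:WH}
\mathsf a(\zeta)\,\tilde{\mathsf a}(\zeta)=1-\varpi(\zeta)\,e^{-\psi(\xi)},\qquad\varpi:=\mathsf b_0\tilde{\mathsf b}_1 .
\end{equation}
The coefficients of $\mathsf b_0$ and $\tilde{\mathsf b}_1$ are entire functions of $\zeta$. Uniformly in $\varepsilon$ and $\zeta\in\mathbb C$,
\begin{equation}\label{eq:bb}
|\mathsf b_0-1|+|\tilde{\mathsf b}_1-\omega|\lesssim\varepsilon|\zeta|\,e^{O(|\zeta|)}.
\end{equation}
\end{lemma}

\begin{proof}
By Theorem \ref{thm:lax}, $\partial_s\Theta(u,v)=M(u)\Theta(u,v)-\Theta(u,v)M(v)$. The matrix $M$ is bounded. By (P3) and \eqref{eq:psi},
\[
M(\pm\infty)=\int\frac{\zeta^2\ell^2}{1-\zeta\ell}\,\mu(d\ell)\;S(\pm\infty)=-\psi(\xi)\,C_\pm\mathsf PC_\pm^{-1}.
\]
Integrate in $s$ and let $u\to+\infty$, $v\to-\infty$. This gives $\partial_s\Sigma_s=-\psi(\xi)[\mathsf P,\Sigma_s]$. So the diagonal entries are constant, and $\mathsf b_1=e^{-\psi}\mathsf b_0$. The identity $\det\Sigma_1=1$ is then \eqref{eq:WH}.

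At time $0$, the initial condition gives $1+h\rho=\rho$ for $u\le-\varepsilon$, and $\rho=0$ for $u\ge\varepsilon$. Thus $S\binom11=0$ on the first half-line, and $(1,0)S=(1,0)$ on the second. At time $1$, the final condition gives $S\binom10=\binom10$ on the first half-line, and $(\omega,-1)S=0$ on the second. Therefore
\begin{equation}\label{eq:bloc}
\mathsf b_0=e^{\zeta\varepsilon}\,(1,0)\,\Theta_0(\varepsilon,-\varepsilon)\binom11,\qquad
\tilde{\mathsf b}_1=e^{\zeta\varepsilon}\,(\omega,-1)\,\Theta_1(\varepsilon,-\varepsilon)\binom10 .
\end{equation}
The coefficients of $S$ at times $0$ and $1$ are bounded uniformly in $\varepsilon$. At time $1$ this is Proposition \ref{prop:mom} iii). At time $0$ it follows from Proposition \ref{prop:mom} iv), because $h_0=\tilde h/(1+T\tilde h)$ and $\rho_0=T(1+T\tilde h)$ with $\tilde h=h_0/(1-Th_0)$. The Dyson series for $\Theta(\varepsilon,-\varepsilon)$ now gives \eqref{eq:bb}.
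\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}
We compute $\mathsf a$ in two ways.

\emph{Wiener--Hopf factorization.} By \eqref{eq:supp} and \eqref{eq:WH}, there is a series $\nu_\varepsilon$ of finite signed measures with
\[
\int e^{\zeta y}\,\nu_\varepsilon(dy)=-\log\mathsf a-\log\tilde{\mathsf a}=\sum_{j\ge1}\frac1j\,\varpi(\zeta)^je^{-j\psi(\xi)} .
\]
The measure that represents $\log\mathsf a$ is supported in $[0,\infty)$, and the one that represents $\log\tilde{\mathsf a}$ is supported in $(-\infty,0]$. Since $\mathsf a(0)=1$,
\begin{equation}\label{eq:loga}
\log\mathsf a(\zeta)=-\int_{(0,\infty)}(e^{\zeta y}-1)\,\nu_\varepsilon(dy).
\end{equation}
Let $\nu_0=\sum_{j\ge1}\frac{\omega^j}jP(\cX_j\in\cdot)$. By \eqref{eq:bb}, $\varpi^j-\omega^j$ equals $\varepsilon\zeta$ times an entire function of size $O(e^{O(|\zeta|)})$. The function $\xi e^{-j\psi(\xi)}$ is of class $C^2$, and together with two derivatives it decays faster than any exponential. Hence the Fourier transform of $\nu_\varepsilon-\nu_0$ is $O(\varepsilon)$ in $H^2(\RR)$. By the Plancherel and Cauchy--Schwarz inequalities,
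\begin{equation}\label{eq:nu}
\int(1+|y|)\,|\nu_\varepsilon-\nu_0|(dy)=O(\varepsilon).
\end{equation}

\emph{Direct computation at time $1$.} For $u\ge-\varepsilon$ put
\[
\binom{\phi_1}{\phi_2}=e^{\zeta(u+\varepsilon)}\,N_{h_1(u)}^{-1}\,\Theta_1(u,-\varepsilon)\binom10 .
\]
Then $\phi_1'=\zeta\rho_1\phi_2$ and $\phi_2'=\zeta\phi_2-h_1'\phi_1$. Also $\phi_1(-\varepsilon)=1$ and $\phi_1(+\infty)=\mathsf a$. So
\begin{equation}\label{eq:adirect}
\mathsf a(\zeta)=1+\zeta\int_{-\varepsilon}^\infty\rho_1\,\phi_2\,du .
\end{equation}
By Proposition \ref{prop:mom} iii), $|\rho_1^{(j)}(u)|\le P(\cX_1>u-1)$, which is integrable at $+\infty$. The function $\phi_2$ is bounded, it is continuous in $\zeta$, and it equals $-h_1$ at $\zeta=0$. Differentiate \eqref{eq:loga} and \eqref{eq:adirect} at $\zeta=0$:
\[
\sum_{j\ge1}\omega^j\,\mathfrak m_j(T_\varepsilon,F_\varepsilon,0)=\langle h_1,\rho_1\rangle=\int y^+\,\nu_\varepsilon(dy).
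\]
With \eqref{eq:nu}, this proves the first claim.

For the second claim, we use the ladder height identity for random walks \cite[Section XVIII.3]{F71}:
\[
1-E\big[\omega^\varsigma e^{\zeta\cX_\varsigma}\big]=\exp\Big\{-\sum_{j\ge1}\frac{\omega^j}jE\big[e^{\zeta\cX_j};\cX_j>0\big]\Big\}.
\]
By \eqref{eq:loga} and \eqref{eq:nu}, it shows that
\[
\lim_{\varepsilon\to0}\big(1-\mathsf a(\zeta)\big)=\frac{E[\omega^\varsigma(e^{\zeta\cX_\varsigma}-1)]}{1-E[\omega^\varsigma]}
=\zeta\int_0^\infty e^{\zeta u}\,\frac{E[\omega^\varsigma;\cX_\varsigma>u]}{1-E[\omega^\varsigma]}\,du .
\]
On the other hand, $\phi_2(u)=-\tilde{\mathsf b}_1e^{\zeta u}$ for $u\ge\varepsilon$, by \eqref{eq:bloc}. For fixed $\zeta$, $\phi_2$ is bounded on $[-\varepsilon,\varepsilon]$ uniformly in $\varepsilon$. So by \eqref{eq:bb} and \eqref{eq:adirect}, the same limit equals $\zeta\int_0^\infty e^{\zeta u}\,\omega\bar\rho\,du$ for every weak-$*$ limit point $\bar\rho$ of $\rho_1$. Uniqueness of the Fourier transform identifies $\omega\bar\rho$ on $(0,\infty)$. \qed

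\section{Large Deviations of the Current}\label{sec:ldp}

In this section $t=n^{3/2}$ is the microscopic time, so that $U_t=\sU_1$.

\subsection{Proof of Theorem \ref{thm:eig}}
Let $Z$ be the operator of Section \ref{sec:general} for the data $(T_\varepsilon,F_\varepsilon,0)$. The operators $\sD(\sqrt{T_\varepsilon})-P_-$ and $\sD(F_\varepsilon)-P_+$ have trace norm $O(\varepsilon n+1)$, and therefore so does $Z-\cT_t$. Apply Propositions \ref{prop:mom} i) and \ref{prop:step}, and let $\varepsilon\to0$:
\[
\frac1n\tr\cT_t^{\,j}\simeq\frac dj\,E[\cX_j^+]=\mathfrak c\,j^{-1/3}=\frac{\mathfrak c}{\Gamma(4/3)}\int_0^\infty e^{-jk^3}\,dk .
\]
This is the theorem for polynomial $\phi_1$. The general case follows from the Weierstrass theorem, since $|\tr\phi(\cT_t)|\le\|\phi_1\|_\infty\tr\cT_t$. \qed

\subsection{Proof of Theorem \ref{thm:ldp}}

\begin{lemma}\label{lem:det}
For $\lambda\in\mathcal I$, the conditional expectation of $e^{\lambda Q_t}$ given the clocks is $\det(1-\omega_\lambda\cT_t)^{-1/2}$.
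\end{lemma}

\begin{proof}
Let $P'=U_t^\top P_+U_t$ and $J=P'-P_+$. Only $\sigma_0$ fails to commute with $P_+$. Summing over the times $s\le t$ at which the clock of the bond $(0,1)$ rings, we get
\[
J=\int_0^tU_s^\top[P_+,A]\,U_s\,ds+\sum_sU_{s-}^\top(\sigma_0P_+\sigma_0-P_+)U_{s-}.
\]
The operators $[P_+,A]$ and $\sigma_0P_+\sigma_0-P_+$ are finitely supported and have trace zero. Hence $J$ is of trace class with $\tr J=0$, and the same display shows that $Q_t=\frac12\langle\eta_0,J\eta_0\rangle$.

The covariance of $\eta_0$ is $\mathbf T=T_-P_-+T_+P_+$. Since $-P_+\le J\le P_-$, the spectrum of $\lambda\mathbf T^{1/2}J\mathbf T^{1/2}$ lies strictly below $1$. So the conditional expectation is $\det(1-\lambda\mathbf TJ)^{-1/2}$.

We now use the normal form of two projections with compact difference \cite{H69}. The space $\mathfrak h$ is the orthogonal sum of $\ker J$, $\ker(J-1)$, $\ker(J+1)$, and planes on which
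\[
P_+=\begin{pmatrix}0&0\\0&1\end{pmatrix},\qquad
P'=\begin{pmatrix}\tau&\sqrt{\tau(1-\tau)}\\\sqrt{\tau(1-\tau)}&1-\tau\end{pmatrix},\qquad0<\tau<1 .
\]
On such a plane, $\tr J=0$, the non-zero eigenvalue of $\cT_t$ is $\tau$, and
\[
\det(1-\lambda\mathbf TJ)=(1-\lambda T_-\tau)(1+\lambda T_+\tau)-\lambda^2T_-T_+\tau(1-\tau)=1-\omega_\lambda\tau .
\]
Since $\tr J=0$, the spaces $\ker(J-1)$ and $\ker(J+1)$ have the same dimension. A pair of vectors, one from each, contributes the factor $(1-\lambda T_-)(1+\lambda T_+)=1-\omega_\lambda$ and one eigenvalue $1$ of $\cT_t$. Finally, $\cT_t$ vanishes on $\ker J$.
\end{proof}

Apply Theorem \ref{thm:eig} to $\phi(\tau)=-\frac12\log(1-\omega_\lambda\tau)$, which is allowed because $\omega_\lambda<1$. With Lemma \ref{lem:det}, this gives the limit $\Lambda(\lambda)$. The function $\Lambda$ is convex and smooth on $\mathcal I$, and
\[
\Lambda'(\lambda)=\frac{\mathfrak c\,\partial_\lambda\omega_\lambda}{2\Gamma(4/3)}\int_0^\infty\frac{dk}{e^{k^3}-\omega_\lambda}.
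\]
At the two ends of $\mathcal I$ we have $\omega_\lambda\to1$ and $\partial_\lambda\omega_\lambda\to\pm(T_-+T_+)$, and the integral diverges. So every $q\in\RR$ equals $\Lambda'(\lambda)$ for some $\lambda\in\mathcal I$.

The LDP follows by the usual G\"artner--Ellis argument. Chebyshev's inequality gives the upper bound on half-lines, and hence on closed sets. Under the law tilted by $e^{\lambda Q_t}$, the variable $Q_t/n$ tends to $\Lambda'(\lambda)$ in probability, which gives the lower bound at $q=\Lambda'(\lambda)$. The level sets of $I$ are compact because $0\in\mathcal I$. \qed

\subsection{Proof of Theorem \ref{thm:profile}}
Under the tilted law and given the clocks, $\eta_0$ is centred Gaussian with covariance $(D-\lambda P')^{-1}$, where $D=\mathbf T^{-1}+\lambda P_+$. Let $\mathbf C$ be the covariance of $P_+\eta_t$, and put $\tilde{\cT}=P_+U_tP_-U_t^\top P_+$. On the range of $P_+$, the resolvent identity gives $\mathbf C=Y(1-\lambda Y)^{-1}$, where
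\[
Y=P_+U_tD^{-1}U_t^\top P_+=T_-\tilde{\cT}+\frac{T_+}{1+\lambda T_+}(1-\tilde{\cT}).
\]
Since $1-\lambda Y=(1-\omega_\lambda\tilde{\cT})/(1+\lambda T_+)$, we get
\[
\mathbf C=T_++\Big(T_++\frac1\lambda\Big)\sum_{j\ge1}\omega_\lambda^j\,\tilde{\cT}^{\,j}.
\]
For the data $(T_\varepsilon,F_\varepsilon,0)$, the traces $\tr(\sD(a)\tilde{\cT}^{\,j})$ and $\tr(\sD(a)\Xi_1Z^{j-1}\Xi_1^\top)$ differ by $O(\varepsilon n+1)$. The series above converges geometrically. By Propositions \ref{prop:mom} ii) and \ref{prop:step}, the bounded variable $\frac1{2n}\tr(\sD(a)\mathbf C)$ is therefore equivalent, in the sense of $\simeq$, to the right-hand side of the theorem.

It remains to average over the tilted law of the clocks. By Lemma \ref{lem:det} and Theorem \ref{thm:eig}, its density has second moment $e^{o(n)}$. By the Cauchy--Schwarz inequality, the convergence still holds in probability under this law. \qed

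\appendix

\section{Fourier Representation}\label{app:fourier}

Let $\hat\eta(k)=\sum_xe^{-ikx}\eta(x)$. For a point $k$ of the circle, $|k|$ is its distance to $2\pi\ZZ$. An integral $\int$ without a differential is the normalized integral over $k\in[-\pi,\pi]$, and $\|\cdot\|_{L^2}$ is the corresponding norm. A subscript $\theta$ on $\hat e$, $\hat A$ or $\hat K$ means evaluation at $k+\theta$.

We have $\hat e(k)=(1-e^{-ik})\mathbf e$ and $\hat K=\hat A-\hat e\hat e^*$. With $q=2\sin(k/2)$,
\[
\hat K=\begin{pmatrix}0&c(e^{ik}-1)\\c(1-e^{-ik})&-q^2\end{pmatrix}\ \text{ for (M)},\qquad\hat K=ic\sin k-q^2\ \text{ for (V)}.
\]
For (M), the eigenvalues solve $\lambda^2+q^2\lambda+c^2q^2=0$. In both models the eigenvalues have negative real part for $k\ne0$. Moreover, $\hat K(k)/k$ is analytic at $0$, where it equals $-i\sum_\alpha c_\alpha\pp_\alpha$. Here the $\pp_\alpha$ are orthogonal projections of rank one with $|\pp_\alpha\mathbf e|^2=1/d$. Since the $c_\alpha$ are distinct, for small $k$ we have
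\[
\hat K(k)=\sum_\alpha\lambda_\alpha(k)\,\pp_\alpha(k),\qquad\lambda_\alpha(k)=-ic_\alpha k-k^2/d+O(k^3),\qquad\pp_\alpha(k)=\pp_\alpha+O(k),
\]
with spectral projections $\pp_\alpha(k)$. Together with compactness away from $0$, this gives $|e^{t\hat K(k)}|\lesssim e^{-c_0t|k|^2}$ for some $c_0>0$.

For a matrix function $m(k)$, let $[\theta,m]$ be the Fourier multiplier $m$ followed by the multiplication by $e^{i\theta x}$. Then
\begin{gather*}
[\theta,m][\theta',m']=[\theta+\theta',m(\cdot+\theta')m'],\qquad\sD(e^{i\theta\cdot})=[\theta,1],\qquad\sE(e^{i\theta\cdot})=[\theta,\hat e_\theta\hat e^*],\\
\cK[\theta,m]=[\theta,\hat K_\theta^*m+m\hat K],\qquad\langle e_x,[\theta,m]e_x\rangle=e^{i\theta x}\int\hat e_\theta^*m\hat e .
\end{gather*}
By Plancherel's theorem, the operator $\int_{-\pi}^\pi[\theta,m_\theta]\frac{d\theta}{2\pi}$ has squared Hilbert--Schmidt norm $\int_{-\pi}^\pi\|m_\theta\|_{L^2}^2\frac{d\theta}{2\pi}$. For a symbol $\mathsf X(\xi,k)$ put $\Op(\mathsf X)=\int_\RR[\xi/n,\mathsf X(\xi,\cdot)]\frac{d\xi}{2\pi}$. Periodizing in $\xi$ and using the Cauchy--Schwarz inequality for the second bound, we get
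\begin{equation}\label{eq:op}
\|\Op(\mathsf X)\|\lesssim\int_\RR\sup_k|\mathsf X(\xi,k)|\,d\xi,\qquad
\|\Op(\mathsf X)\|_2^2\lesssim n\int_\RR\langle\xi\rangle^2\,\|\mathsf X(\xi,\cdot)\|_{L^2}^2\,d\xi .
\end{equation}

Throughout the appendices $z=n^{-3/2}$. We have $(z-\cK)^{-1}[\theta,m]=[\theta,\mathcal G_\theta m]$, where
\begin{equation}\label{eq:G}
\mathcal G_\theta m=\int_0^\infty e^{-zt}e^{t\hat K_\theta^*}m\,e^{t\hat K}\,dt,\qquad|\mathcal G_\theta m(k)|\lesssim\frac{|m(k)|}{z+|k|^2+|k+\theta|^2}.
\end{equation}
Suppose that $\theta=\xi/n$, $\sqrt n\,k\to\kappa\ne0$ and $n\,m(k)\to m_\infty$. Then
\begin{equation}\label{eq:Glim}
\mathcal G_\theta m(k)=\sum_{\alpha,\alpha'}\frac{\pp_\alpha(k+\theta)^*\,m(k)\,\pp_{\alpha'}(k)}{z-\overline{\lambda_\alpha(k+\theta)}-\lambda_{\alpha'}(k)}
\longrightarrow\frac d{2\kappa^2}\sum_\alpha\frac{\pp_\alpha m_\infty\pp_\alpha}{1-i\xi\ell_\alpha(\kappa)} .
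\end{equation}
Indeed, $n$ times the denominator tends to $2\kappa^2/d-ic_\alpha\xi$ if $\alpha=\alpha'$, and to infinity otherwise.

Now define
\[
j_\theta=\hat K_\theta^*+\hat K+2\hat e_\theta\hat e^*,\qquad m_\theta=\mathcal G_\theta j_\theta,\qquad\beta(\theta)=\int\hat e_\theta^*(1+m_\theta)\hat e-2 .
\]
Note that $[\theta,j_\theta]=\cK\sD(e^{i\theta\cdot})+2\sE(e^{i\theta\cdot})$.

\begin{lemma}\label{lem:lin}
We have
\[
|m_\theta(k)|\lesssim1\wedge\frac{|\theta|}{z+|k|^2},\qquad|\beta(\theta)|\lesssim|\theta|^{3/2}+z\|m_\theta\|_{L^2}.
\]
If $\sqrt n\,k\to\kappa\ne0$, then $m_{\xi/n}(k)\to\sum_\alpha\frac{i\xi\ell_\alpha(\kappa)}{1-i\xi\ell_\alpha(\kappa)}\pp_\alpha$. Moreover, $n^{3/2}\beta(\xi/n)\to-\frac d2\psi(\xi)$.
\end{lemma}

\begin{proof}
Let $\tilde j_\theta=\hat K_\theta^*+\hat K+2\hat e\hat e_\theta^*$. Both $j_\theta$ and $\tilde j_\theta$ are smooth and vanish at $\theta=0$. Their $\theta$-derivative at $\theta=k=0$ is $i\sum c_\alpha\pp_\alpha$. So \eqref{eq:G} gives $|m_\theta|\lesssim|\theta|/(z+|k|^2)$, and \eqref{eq:Glim} gives the limit of $m_{\xi/n}$. The bound $|m_\theta|\lesssim1$ follows from $1+m_\theta=\mathcal G_\theta(z+2\hat e_\theta\hat e^*)$ and \eqref{eq:G}.

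Take the trace of the equation $zm_\theta-\hat K_\theta^*m_\theta-m_\theta\hat K=j_\theta$, and integrate over $k$. Since $\int\tr(\hat A-\hat A_\theta)=0$ and $\int|\hat e|^2=2$, the result can be written as
\[
\beta(\theta)=\frac12\int\tr\big(m_\theta(\tilde j_\theta-z)\big)-\int|\hat e_\theta-\hat e|^2 .
\]
The last integral is $O(|\theta|^2)$, and $\int|m_\theta|\lesssim|\theta|^{1/2}$. This proves the bound on $\beta$. Substitute $k=\kappa/\sqrt n$ and use dominated convergence:
\[
n^{3/2}\beta(\xi/n)\to\frac12\sum_\alpha\int_\RR ic_\alpha\xi\,\frac{i\xi\ell_\alpha(\kappa)}{1-i\xi\ell_\alpha(\kappa)}\,\frac{d\kappa}{2\pi}.
\]
Since $c_\alpha=2\kappa^2\ell_\alpha(\kappa)/d$, this equals $-\frac d2\psi(\xi)$, by \eqref{eq:mu} and \eqref{eq:psi}.
\end{proof}

\section{The Corrector}\label{app:corr}

We prove Proposition \ref{prop:corr}. For each $s$, define $W=O(\omega)$ order by order through the operator Riccati equation
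\begin{equation}\label{eq:ric}
(z-\cK)W=\cK\sD(h)+2\sE(h)+2W\sE(\rho)W .
\end{equation}
Its coefficients are real symmetric operators. With $H=\sD(h)+W$ and $\beta_x=\langle e_x,He_x\rangle-2h(\frac xn)$, equation \eqref{eq:ric} reads
\begin{equation}\label{eq:LH}
\cL H+2W\sE(\rho)W=zW+\sum_x\beta_x\,e_xe_x^\top .
\end{equation}

\emph{The symbol of $W$.} We claim that $W=\Op(\sW)$ with $\sW(\xi,k)=\hat h(\xi)\,m_{\xi/n}(k)+\sW^\sharp(\xi,k)$, where for every $N$
\begin{equation}\label{eq:symb}
|\sW(\xi,k)|\lesssim\frac{\langle\xi\rangle^{-N}}{1+n|k|^2},\qquad|\sW^\sharp(\xi,k)|\lesssim\frac{\langle\xi\rangle^{-N}}{(1+n|k|^2)^2},
\end{equation}
and that, if $\sqrt n\,k\to\kappa\ne0$ and $\ell_\alpha=\ell_\alpha(\kappa)$,
\begin{equation}\label{eq:symlim}
\sW(\xi,k)\to\sum_\alpha\hat f_{\ell_\alpha}(\xi)\,\pp_\alpha,\qquad
\sW^\sharp(\xi,k)\to\sum_\alpha\frac{\widehat{\rho f_{\ell_\alpha}^2}(\xi)}{1-i\xi\ell_\alpha}\,\pp_\alpha .
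\end{equation}
We argue by induction on the order. By Lemma \ref{lem:lin} and \eqref{eq:fg}, the claims for $\sW$ follow from those for $\sW^\sharp$ at the same order. Now $\sW^\sharp(\xi,\cdot)=2\mathcal G_{\xi/n}\mathsf V(\xi,\cdot)$, where $\mathsf V$ is the symbol of $W\sE(\rho)W$:
\[
\mathsf V(\xi,k)=\iint\sW(\xi-\xi_1-\xi_2,k_2)\,\hat e(k_2)\,\hat\rho(\xi_2)\,\hat e(k_1)^*\,\sW(\xi_1,k)\,\frac{d\xi_1d\xi_2}{(2\pi)^2}.
\]
Here $k_1=k+\xi_1/n$ and $k_2=k_1+\xi_2/n$. This expression involves only lower orders of $\sW$. We have
\[
|k+\xi/n|^2\lesssim\langle\xi\rangle^2(|k|^2+z),\qquad(1+n|k+\xi/n|^2)^{-1}\lesssim\langle\xi\rangle^2(1+n|k|^2)^{-1}.
\]
Hence $|\mathsf V|\lesssim\langle\xi\rangle^{-N}(|k|^2+z)(1+n|k|^2)^{-2}$, and \eqref{eq:G} gives \eqref{eq:symb}. By dominated convergence,
\[
n\mathsf V(\xi,k)\to\kappa^2\sum_{\alpha,\alpha'}(f_{\ell_\alpha}\,\rho\,f_{\ell_{\alpha'}})^\wedge(\xi)\;\pp_\alpha\mathbf e\mathbf e^*\pp_{\alpha'} .
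\]
Since $\pp_\alpha\mathbf e\mathbf e^*\pp_\alpha=\pp_\alpha/d$, \eqref{eq:Glim} gives \eqref{eq:symlim}. This proves the claim.

Each coefficient of $\sW$ is a sum of multilinear expressions in the coefficients of $h$ and $\rho$, and the constants in \eqref{eq:symb} depend on finitely many of their seminorms. So the bounds are uniform in $s$, and they also hold for $\partial_s\sW$. Item i) follows from \eqref{eq:op}.

\emph{The diagonal term.} We have
\[
\beta_x=\int_\RR e^{i\xi x/n}\Big\{\hat h(\xi)\,\beta(\xi/n)+\int\hat e_{\xi/n}^*\,\sW^\sharp(\xi,\cdot)\,\hat e\Big\}\frac{d\xi}{2\pi}.
\]
By Lemma \ref{lem:lin} and \eqref{eq:symb}, $n^{3/2}$ times the braces is $O(\langle\xi\rangle^{-N})$. By \eqref{eq:symlim} and \eqref{eq:mu}, it converges to the Fourier transform of $\frac d2\{\LL h+\int R_\ell(\rho f_\ell^2)\mu(d\ell)\}=\frac d2b$. With \eqref{eq:op}, we obtain
\begin{equation}\label{eq:beta}
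\sup_x|\beta_x|\lesssim n^{-3/2},\qquad\sum_x\beta_x^2\lesssim n^{-2},\qquad\sum_x\big|n^{3/2}\beta_x-\tfrac d2b(\tfrac xn)\big|^2=o(n).
\end{equation}

\emph{The vectors $w_x$.} The difference $w_x-We_x=(\sD(h)-h(\frac xn))e_x-\frac12\beta_xe_x$ satisfies
\begin{equation}\label{eq:wW}
\sup_x|w_x-We_x|\lesssim n^{-1},\qquad\sum_x|w_x-We_x|^2\lesssim n^{-1}.
\end{equation}
It thus suffices to prove ii) and iii) for $We_x$. The sums $\sum|We_x|^2$ and $\sum|W(e_{x+1}-e_x)|^2$ are the squared Hilbert--Schmidt norms of the operators with symbols $\sW\hat e$ and $\sW\hat e\,(e^{-ik}-1)$. By \eqref{eq:op} and \eqref{eq:symb}, they are bounded by constants times
\[
n\int\frac{|k|^2}{(1+n|k|^2)^2}\lesssim n^{-1/2}\qquad\text{and}\qquad n\int\frac{|k|^4}{(1+n|k|^2)^2}\lesssim n^{-1}.
\]
Next, by Plancherel's theorem,
\[
n^{3/4}|We_x|=\Big\|\int_\RR e^{i\xi x/n}\,\mathsf y_n(\xi,\kappa)\,\frac{d\xi}{2\pi}\Big\|_{L^2(d\kappa/2\pi)},\qquad
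\mathsf y_n=\sqrt n\,(\sW\hat e)\Big(\xi,\frac\kappa{\sqrt n}-\frac\xi n\Big)\mathbf 1_{|\kappa|\le\pi\sqrt n}.
\]
We have $|\mathsf y_n|\lesssim\langle\xi\rangle^{-2}\langle\kappa\rangle^{-1}$, which completes the proof of ii). By \eqref{eq:symlim}, $\mathsf y_n$ converges in $L^1(d\xi;L^2(d\kappa))$. The Riemann--Lebesgue lemma, applied to its limit, gives iii).

Finally, $W\sE(\rho)W=\sum_x\rho(\frac xn)(We_x)(We_x)^\top$. By ii) and \eqref{eq:wW}, this differs from $\sum_x\rho(\frac xn)w_xw_x^\top$ by $O(n^{-3/4})$ in trace norm. Multiply \eqref{eq:LH} by $n^{3/2}$ and use i) and \eqref{eq:beta}. This gives iv). \qed

\section{Smoothing by the Linear Evolution}\label{app:smooth}

We prove Proposition \ref{prop:smooth}. We have $\cL[\theta,m]=[\theta,\cL_\theta m]$, where
\[
\cL_\theta m=\hat K_\theta^*m+m\hat K+\hat e_\theta\hat e^*\int\hat e_\theta^*m\hat e .
\]
The operators $\cL_\theta$ are bounded on $L^2$ and continuous in $\theta$. Since $e^{r\cL}$ contracts the Hilbert--Schmidt norm, each $e^{r\cL_\theta}$ is a contraction. We first show that
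\begin{equation}\label{eq:fiber}
\lim_{\theta\to0,\ r\to\infty}\big\|e^{r\cL_\theta}m-e^{-r\psi(\theta)}\big\|_{L^2}=0\qquad\text{for }m=1\text{ and for }m=\tfrac d2\hat e_\theta\hat e^* .
\end{equation}

\emph{The fibre $\theta=0$.} Let $\mathsf k_r=e^{r\hat K^*}\hat e\hat e^*e^{r\hat K}\ge0$. Since $\hat K+\hat K^*=-2\hat e\hat e^*$, we have $\int_0^\infty\mathsf k_r\,dr=\frac12$ for $k\ne0$. Hence $p(r)=\int\hat e^*\mathsf k_r\hat e$ is a continuous probability density, and $p(r)\lesssim(1+r)^{-5/2}$. By Duhamel's formula,
\[
e^{r\cL_0}(\hat e\hat e^*)=\mathsf k_r+\int_0^rv(r-r')\,\mathsf k_{r'}\,dr',\qquad\text{where }v=p+p*v .
\]
The density $p$ has a finite mean and is directly Riemann integrable. By the key renewal theorem \cite[Section XI.1]{F71}, $v(r)$ converges as $r\to\infty$. So $e^{r\cL_0}(\hat e\hat e^*)$ converges in $L^2$ to a multiple of the identity. The multiple is $2/d$, because $\int\tr(\cL_0m)=0$ for every $m$.

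Put $\mathsf Y_\theta=1-\frac d2\hat e_\theta\hat e^*$. Since $\cL_01=0$, we have shown that $e^{r\cL_0}\mathsf Y_0\to0$. By continuity in $\theta$ and contraction, for each $\epsilon>0$ there are $r_0$ and $\theta_0>0$ such that
\begin{equation}\label{eq:Y}
\|e^{r\cL_\theta}\mathsf Y_\theta\|_{L^2}\le\epsilon\qquad\text{for }r\ge r_0,\ |\theta|\le\theta_0 .
\end{equation}
In particular it suffices to prove \eqref{eq:fiber} for $m=1$.

\emph{Small $\theta\ne0$.} Apply Lemma \ref{lem:lin} with the scaling parameter $1/|\theta|$, so that $z=|\theta|^{3/2}$. As $\theta\to0$, we have $\|m_\theta\|_{L^2}\to0$ and
\[
(\cL_\theta+\psi(\theta))(1+m_\theta)=zm_\theta+\beta(\theta)\hat e_\theta\hat e^*+\psi(\theta)(1+m_\theta)=\psi(\theta)\mathsf Y_\theta+o(|\theta|^{3/2})
\]
in $L^2$. Recall that $\operatorname{Re}\psi(\theta)$ and $|\psi(\theta)|$ are positive multiples of $|\theta|^{3/2}$. Duhamel's formula and \eqref{eq:Y} give, uniformly in $r$,
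\[
\big\|(e^{r\cL_\theta}-e^{-r\psi(\theta)})(1+m_\theta)\big\|_{L^2}\lesssim r_0|\theta|^{3/2}+\epsilon+o(1).
\]
This proves \eqref{eq:fiber}.

\emph{Conclusion.} By hypothesis, $\int_{\theta_0\le|\theta|\le\pi}|\hat a(\theta)|^2d\theta=o(n)$ for every $\theta_0>0$. So \eqref{eq:fiber}, with $r=\delta n^{3/2}$, shows that $\|e^{\delta n^{3/2}\cL}\phi-\sD(\tilde a)\|_2=o(\sqrt n)$. Here $\tilde a$ is the sequence with Fourier transform $e^{-\delta\psi(n\theta)}\hat a(\theta)$ on $[-\pi,\pi]$. The Fourier transform of $\bar a$ is $\hat a(\xi/n)(1-e^{-i\xi/n})/(i\xi)$. Hence $\sD(\tilde a)-\sD(e^{\delta\LL}\bar a)$ has a symbol of size $O(n^{-1}|\xi|\,|e^{-\delta\psi(\xi)}\hat{\bar a}(\xi)|)$. By \eqref{eq:op}, its Hilbert--Schmidt norm tends to zero. \qed

\section{Long-Distance Transport}\label{app:tail}

We prove Proposition \ref{prop:tail}. Let
\[
a_x=\chi\Big(\frac x{Ln}\Big)-\chi\Big(\frac{x-x_0}{Ln}\Big).
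\]
This sequence has finite support. Letting $x_0\to\infty$ and using Fatou's lemma, we see that it suffices to bound the exponential moments of $\sup_{s\le t}\|\sU_s\sD(a)\sU_s^\top-\sD(a)\|_2^2$ uniformly in $x_0$. Summation by parts gives $|\hat a(\theta)|\lesssim|\theta|^{-1}(1+Ln|\theta|)^{-2}$.

Define
\[
H=\sD(a)+W:=(z-\cK)^{-1}\big(z\sD(a)+2\sE(a)\big).
\]
The map $a\mapsto H$ preserves positivity and sends $1$ to $1$. Hence $\|H\|\le\|a\|_\infty$. Moreover,
\[
W=\int_{-\pi}^\pi\hat a(\theta)\,[\theta,m_\theta]\,\frac{d\theta}{2\pi},\qquad
\cL H=zW+\int_{-\pi}^\pi\hat a(\theta)\,\beta(\theta)\,[\theta,\hat e_\theta\hat e^*]\,\frac{d\theta}{2\pi}.
\]
By Lemma \ref{lem:lin}, $\int_{-\pi}^\pi\theta^{-2}|m_\theta(k)|^2d\theta\lesssim(z+|k|^2)^{-1}$ and $\int|k|^2|m_\theta|^2\lesssim|\theta|^{3/2}$. Also $\mathfrak D(\sD(a))\lesssim(Ln)^{-1}$ and $\mathfrak D(W)\le\sum_x|We_x|^2$. Therefore
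\begin{equation}\label{eq:tailb}
\|W\|_2^2\lesssim n^{3/4},\qquad n^3\|\cL H\|_2^2\lesssim n^{3/4}+nL^{-2},\qquad n^{3/2}\,\mathfrak D(H)\lesssim nL^{-1/2}.
\end{equation}

Let $y_s=\|\sU_sH\sU_s^\top-H\|_2^2=2\tr H^2-2\tr(H\,\sU_sH\sU_s^\top)$. It\^o's formula applies, by finite-rank approximation of the second factor $H$. By \eqref{eq:dir} and \eqref{eq:tailb}, the drift of $y_s$ is
\[
-2n^{3/2}\tr\big(\cL H\;\sU_sH\sU_s^\top\big)\le n^{3/2}\big(4\mathfrak D(H)+2\sqrt{y_s}\,\|\cL H\|_2\big)\le y_s+C(nL^{-1/2}+n^{3/4}).
\]
The martingale part $\mathcal M$ has jumps $O(|w_x(H)|)$, which are bounded, and its bracket is $O(nL^{-1/2})$. By Gronwall's inequality,
\[
\sup_{s\le t}\|\sU_s\sD(a)\sU_s^\top-\sD(a)\|_2^2\le2\sup_{s\le t}y_s+8\|W\|_2^2\lesssim nL^{-1/2}+n^{3/4}+\sup_{s\le t}|\mathcal M_s| .
\]
The proposition now follows from \eqref{eq:mart}. \qed

\begin{thebibliography}{BDGJL15}

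\bibitem[ABC22]{ABC22} M.~J. Ablowitz, J.~B. Been and L.~D. Carr. Fractional integrable nonlinear soliton equations. \emph{Phys. Rev. Lett.} 128:184101, 2022.

\bibitem[BH26]{BH26} J.~Barr\'e and H.~Horii. Large deviations, gradient flows and fluctuating hydrodynamics for fractional diffusion. arXiv:2610.18182.

\bibitem[BBO06]{BBO06} G.~Basile, C.~Bernardin and S.~Olla. Momentum conserving model with anomalous thermal conductivity in low dimensional systems. \emph{Phys. Rev. Lett.} 96:204303, 2006.

\bibitem[BJ19]{BJ19} D.~Bernard and T.~Jin. Open quantum symmetric simple exclusion process. \emph{Phys. Rev. Lett.} 123:080601, 2019.

\bibitem[BC25]{BC25} C.~Bernardin and R.~Chetrite. Macroscopic Fluctuation Theory for Ginzburg--Landau dynamics with long range interactions. arXiv:2405.08212.

\bibitem[BGJ16]{BGJ16} C.~Bernardin, P.~Gon\c calves and M.~Jara. $3/4$-fractional superdiffusion in a system of harmonic oscillators perturbed by a conservative noise. \emph{Arch. Ration. Mech. Anal.} 220:505--542, 2016.

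\bibitem[BGM26]{BGM26} C.~Bernardin, P.~Gon\c calves and J.~P. Mangi. Fractional Macroscopic Fluctuation Theory for a superdiffusive Ginzburg--Landau dynamics. arXiv:2603.25957.

\bibitem[BS12]{BS12} C.~Bernardin and G.~Stoltz. Anomalous diffusion for a class of systems with two conserved quantities. \emph{Nonlinearity} 25:1099--1133, 2012.

\bibitem[BDGJL15]{BDGJL15} L.~Bertini, A.~De~Sole, D.~Gabrielli, G.~Jona-Lasinio and C.~Landim. Macroscopic fluctuation theory. \emph{Rev. Mod. Phys.} 87:593--636, 2015.

\bibitem[BGL05]{BGL05} L.~Bertini, D.~Gabrielli and J.~L. Lebowitz. Large deviations for a stochastic model of heat flow. \emph{J. Stat. Phys.} 121:843--885, 2005.

\bibitem[BSM22]{BSM22} E.~Bettelheim, N.~R. Smith and B.~Meerson. Inverse scattering method solves the problem of full statistics of nonstationary heat transfer in the Kipnis--Marchioro--Presutti model. \emph{Phys. Rev. Lett.} 128:130602, 2022.

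\bibitem[BDG10]{BDG10} \'E.~Brunet, B.~Derrida and A.~Gerschenfeld. Fluctuations of the heat flux of a one-dimensional hard particle gas. \emph{Europhys. Lett.} 90:20004, 2010.

\bibitem[DG09a]{DG09a} B.~Derrida and A.~Gerschenfeld. Current fluctuations of the one dimensional symmetric simple exclusion process with step initial condition. \emph{J. Stat. Phys.} 136:1--15, 2009.

\bibitem[DG09b]{DG09b} B.~Derrida and A.~Gerschenfeld. Current fluctuations in one dimensional diffusive systems with a step initial density profile. \emph{J. Stat. Phys.} 137:978--1000, 2009.

\bibitem[DSD13]{DSD13} A.~Dhar, K.~Saito and B.~Derrida. Exact solution of a L\'evy walk model for anomalous heat transport. \emph{Phys. Rev. E} 87:010103, 2013.

\bibitem[DSR18]{DSR18} A.~Dhar, K.~Saito and A.~Roy. Energy current cumulants in one-dimensional systems in equilibrium. \emph{Phys. Rev. Lett.} 120:220603, 2018.

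\bibitem[Fel71]{F71} W.~Feller. \emph{An Introduction to Probability Theory and Its Applications}, Vol.~II, second edition. Wiley, 1971.

\bibitem[GPRIB22]{GPRIB22} A.~Grabsch, A.~Poncet, P.~Rizkallah, P.~Illien and O.~B\'enichou. Exact closure and solution for spatial correlations in single-file diffusion. \emph{Sci. Adv.} 8:eabm5043, 2022.

\bibitem[Hal69]{H69} P.~R. Halmos. Two subspaces. \emph{Trans. Amer. Math. Soc.} 144:381--389, 1969.

\bibitem[JKO15]{JKO15} M.~Jara, T.~Komorowski and S.~Olla. Superdiffusion of energy in a chain of harmonic oscillators with noise. \emph{Comm. Math. Phys.} 339:407--453, 2015.

\bibitem[KV19]{KV19} R.~Killip and M.~Vi\c san. KdV is well-posed in $H^{-1}$. \emph{Ann. of Math.} 190:249--305, 2019.

\bibitem[KO25]{KO25} T.~Komorowski and S.~Olla. Thermal boundary conditions in fractional superdiffusion of energy. arXiv:2505.06952.

\bibitem[KLD21]{KLD21} A.~Krajenbrink and P.~Le~Doussal. Inverse scattering of the Zakharov--Shabat system solves the weak noise theory of the Kardar--Parisi--Zhang equation. \emph{Phys. Rev. Lett.} 127:064101, 2021.

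\bibitem[KBSKD19]{KBSKD19} A.~Kundu, C.~Bernardin, K.~Saito, A.~Kundu and A.~Dhar. Fractional equation description of an open anomalous heat conduction set-up. \emph{J. Stat. Mech.} 013205, 2019.

\bibitem[LLP03]{LLP03} S.~Lepri, R.~Livi and A.~Politi. Thermal conduction in classical low-dimensional lattices. \emph{Phys. Rep.} 377:1--80, 2003.

\bibitem[LMP09]{LMP09} S.~Lepri, C.~Mej\'ia-Monasterio and A.~Politi. A stochastic model of anomalous heat transport: analytical solution of the steady state. \emph{J. Phys. A} 42:025001, 2009.

\bibitem[LL93]{LL93} L.~S. Levitov and G.~B. Lesovik. Charge distribution in quantum shot noise. \emph{JETP Lett.} 58:230--235, 1993.

\bibitem[MMS22]{MMS22} K.~Mallick, H.~Moriya and T.~Sasamoto. Exact solution of the macroscopic fluctuation theory for the symmetric exclusion process. \emph{Phys. Rev. Lett.} 129:040601, 2022.

\bibitem[TKL08]{TKL08} J.~Tailleur, J.~Kurchan and V.~Lecomte. Mapping out-of-equilibrium into equilibrium in one-dimensional transport models. \emph{J. Phys. A} 41:505001, 2008.

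\bibitem[Tak77]{T77} L.~A. Takhtajan. Integration of the continuous Heisenberg spin chain through the inverse scattering method. \emph{Phys. Lett. A} 64:235--237, 1977.

\end{thebibliography}
\end{document}
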